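\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\conn}{\leftrightarrow}

\title{Random forests and percolation below six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arboreal gas is the random forest in which every edge carries a weight $\beta$. Bauerschmidt, Crawford, Helmuth and Swan raised the question of whether its upper critical dimension is six, like that of percolation, or four, like that of the Heisenberg model. We show that it is at least six: its critical triangle diagram diverges in dimensions $d\le5$, and the mean-field exponents are incompatible there. The divergence is proved with no hypothesis on critical exponents, and the proof also applies to Bernoulli percolation. In particular, the Aizenman--Newman triangle condition fails on $\Z^4$ and $\Z^5$. The same argument shows that the bubble diagram of the self-avoiding walk diverges on $\Z^3$. The main step is that a finite diagram forces the environment seen from a long critical path to be ergodic, and hence forces the path to be at most diffusive, up to subpolynomial factors.
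\end{abstract}

\maketitle

\section{The arboreal gas and its critical dimension}

\subsection{Definition and main results}

Fix $\beta>0$ and a finite graph. The \emph{arboreal gas} is the random acyclic set of edges $F$ with law $\PP[F]=\beta^{|F|}/Z$. We write $T_x$ for the tree containing $x$, and $x\conn y$ if $y\in T_x$. On $\Z^2$ there is no infinite tree for any $\beta$ \cite{BCHS}, while for $d\ge3$ there is one when $\beta$ is large \cite{BCH}. One expects the critical exponents to take their mean-field values above some \emph{upper critical dimension}. Its value is raised as a puzzle in \cite[Section~1.2]{BCHS}. The model has a continuous symmetry, which suggests $4$, but it is also a percolation model, which suggests $6$.

Let $d\ge2$, and let $\PP_{N,\beta}$ be the arboreal gas on the torus $(\Z/N\Z)^d$, $N\ge3$. We call $\tau\colon\Z^d\to[0,1]$ a \emph{limiting two-point function} at $\beta$ if $\PP_{N,\beta}[0\conn x]\to\tau(x)$ for every $x$ along some sequence $N\to\infty$. Set
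\[
\beta_c=\inf\{\beta:\sup\nolimits_N\E_{N,\beta}|T_0|=\infty\}.
\]
For $d\ge3$ we have $0<\beta_c<\infty$ by \cite[Proposition~1.1]{BCHS} and \cite[Theorem~1.1]{BCH}. No limiting two-point function at $\beta_c$ is summable; see Appendix~\ref{app}. With $\Lambda_R=[-R,R]^d\cap\Z^d$, define
\[
\nabla(\tau)=\sum_{x,y\in\Z^d}\tau(x)\tau(y-x)\tau(y),\qquad S_\tau(R)=\sum_{x\in\Lambda_R}\tau(x).
\]
The first quantity is the \emph{triangle diagram}. For percolation, its finiteness at the critical point is the standard criterion for mean-field behaviour \cite{AN,BA}.

\begin{theorem}\label{thm:forest}
Let $\tau$ be a limiting two-point function of the arboreal gas with $\sum_x\tau(x)=\infty$. If $\nabla(\tau)<\infty$, then
\begin{equation}\label{e:main}
S_\tau(R)\ge R^{2-o(1)}\qquad\text{as }R\to\infty,
\end{equation}
and $d\ge6$. In particular, the triangle diagram diverges at $\beta_c$ for $d=3,4,5$.
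\end{theorem}

The next proposition says that the mean-field exponents themselves cannot hold below six dimensions.

\begin{proposition}\label{prop:hyper}
Let $\tau$ be a limiting two-point function, and let $\PP$ be a weak limit of $\PP_{N,\beta}$ along the same sequence. Suppose that $\PP[|T_0|\ge k]\le Ck^{-1/\delta}$ for some $\delta>1$ and all $k\ge1$. Then $S_\tau(R)\le C'R^{d(\delta-1)/(\delta+1)}$ for $R\ge1$. Hence the mean-field behaviours $\delta=2$ and $\tau(x)\asymp|x|^{2-d}$ are incompatible if $d<6$.
\end{proposition}

So the upper critical dimension of the arboreal gas is not four. For Bernoulli percolation, inequalities like Proposition~\ref{prop:hyper} are classical. We know of no counterpart of Theorem~\ref{thm:forest} for percolation in dimensions four and five, and our proof provides one.

\begin{theorem}\label{thm:perc}
Let $\tau(x)=\PP_{p_c}[0\conn x]$ be the two-point function of critical Bernoulli bond percolation on $\Z^d$, $d\ge2$. If $\nabla(\tau)<\infty$, then \eqref{e:main} holds and $d\ge6$. In particular, the triangle condition fails for every $d\le5$.
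\end{theorem}

Young's inequality gives $\nabla(\tau)\le\|\tau\|_{3/2}^3$, so we obtain a lower bound on the critical two-point function.

\begin{corollary}
For $d=3,4,5$, both the critical arboreal gas and critical percolation satisfy $\sum_x\tau(x)^{3/2}=\infty$. In particular, $\tau(x)$ is not $O(|x|^{-a})$ for any $a>2d/3$.
\end{corollary}

For the self-avoiding walk, the bubble plays the role of the triangle \cite{MS}. Let $\tau(x)=\sum_\gamma\mu_d^{-|\gamma|}$, where the sum runs over self-avoiding paths from $0$ to $x$ in $\Z^d$ and $\mu_d$ is the connective constant.

\begin{theorem}\label{thm:saw}
If the critical self-avoiding walk on $\Z^d$, $d\ge2$, satisfies $\sum_x\tau(x)^2<\infty$, then \eqref{e:main} holds and $d\ge4$. In particular, the bubble diagram diverges on $\Z^3$.
\end{theorem}

The three theorems have a common proof, which we now describe. A finite triangle implies $S_\tau(R)=O(R^{d/3})$, so the content is in \eqref{e:main}. We choose a long critical path and a uniform point on it. As the length grows, the picture seen from that point becomes stationary. Finiteness of the diagram has two consequences.
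\begin{itemize}
\item Two independent long paths can be glued at bounded cost. The glued path must again look stationary, so any two long paths have the same local statistics. The stationary limit is therefore ergodic.
\item The two halves of a path interact only through a bounded neighbourhood of the point between them.
\end{itemize}
Together these make the displacements of the two halves asymptotically independent. It follows that a path of length $n$ travels a distance at most $n^{1/2+o(1)}$, which gives \eqref{e:main}. The argument needs no small parameter and no rate of mixing.

\subsection{Context and conjectured behaviour}

Critical percolation satisfies the triangle condition for $d\ge11$, and for sufficiently spread-out models when $d>6$ \cite{HS90,FH}. The self-avoiding walk has a finite bubble for $d\ge5$ \cite{HS92}. The thresholds $6$ and $4$ in Theorems~\ref{thm:perc} and~\ref{thm:saw} are therefore the expected ones. Our method does not decide the borderline dimension itself, because of the $o(1)$ in \eqref{e:main}.

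\begin{conjecture}
For the arboreal gas at $\beta_c$, the triangle diagram is finite if and only if $d>6$.
\end{conjecture}

We prove this conjecture only for $d\le5$. We also do not show that any single critical exponent differs from its mean-field value. Two further conjectures of \cite{BCHS}, negative correlation of arbitrary pairs of edges and uniqueness of the phase transition, are neither used nor proved here.

\subsection{Related literature}

The fermionic representation of the arboreal gas goes back to \cite{CJSSS}, and its hyperbolic form to \cite{BCHS}. Numerical and field-theoretic evidence for the critical dimension $6$ is in \cite{DGS,FGKT}. The rigorous results of \cite{BCH} for $d\ge3$ concern large $\beta$, and \cite{HH} concerns the number of infinite trees. See \cite{CR,TZ} for recent work on negative correlation.

For percolation, Chayes and Chayes \cite{CC} and Tasaki \cite{Tas} showed that the exponents cannot all be mean-field when $d<6$. Proposition~\ref{prop:hyper} is the analogue of such a hyperscaling inequality; its proof is closest to that in \cite{Hut21}. These inequalities do not show that the triangle diverges. They involve a spatial exponent, whereas the exponents derived from the triangle condition in \cite{AN,BA,KN,Hut22} describe volumes and intrinsic distances. The general lower bound coming from Hammersley's argument \cite{Ham} is $S_\tau(R)\ge cR$, which is borderline for $d=3$ and insufficient for $d=4,5$. The bound \eqref{e:main} supplies the missing spatial information.

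Several ingredients are borrowed. Joining two distant clusters by a modification in a box, with errors controlled by the open triangle, comes from \cite{AN,BA}. The surgery on paths is of the kind used in Kesten's pattern theorem \cite{Kes}. Linear intrinsic volume growth under the triangle condition (Lemma~\ref{lem:growth}) is known for percolation \cite{KN,Sap}. The passage from ergodicity to mixing, and from mixing to nearly linear variance, is inspired by the work of Bradley \cite{Bra} and Ibragimov \cite{Ibr} on stationary sequences. Theorem~\ref{thm:LY} is proved by the method of stable polynomials \cite{HL,LS,BB}.

\subsection{Outline}

In Section~\ref{sec:pin} we derive from the $\mathbb H^{0|2}$ model the inequalities that replace independence for the arboreal gas, and we prove Proposition~\ref{prop:hyper}. Section~\ref{sec:diff} proves a diffusive bound under four abstract hypotheses. We verify these for the arboreal gas and the self-avoiding walk in Section~\ref{sec:paths}, and for percolation in Section~\ref{sec:perc}.

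All paths are self-avoiding. A path is identified with its vertex set when it appears as the argument of a set function. Constants $c,C$ may change from line to line.

\section{Pinning inequalities from the $\mathbb H^{0|2}$ model}\label{sec:pin}

In this section the graph is finite and has degrees at most $2d$. A forest \emph{separates} a set $S$ if no tree contains two points of $S$. Let $Z(S)$ be the total weight of the forests separating $S$, and put
\[
\zeta(S)=\frac{Z(S)}{Z(\emptyset)},\qquad g_x(S)=\frac{\zeta(S\cup\{x\})}{\zeta(S)}\quad(x\notin S).
\]
Thus $\zeta(\emptyset)=\zeta(\{x\})=1$ and $1-g_x(\{y\})=\PP[x\conn y]$. Deleting the edges of a path $\gamma$ from a forest that contains it gives
\begin{equation}\label{e:path}
\PP[\gamma\subset F]=\beta^{|\gamma|}\zeta(\gamma),\qquad
1-g_x(S)=\sum_{\gamma:x\to S}\beta^{|\gamma|}\frac{\zeta(S\cup\gamma)}{\zeta(S)}.
\end{equation}
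The sum is over paths from $x$ that meet $S$ only at their final vertex.

A polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane. We use three standard facts.
\begin{enumerate}
\item Differentiation, setting a variable to a real value, and identifying variables each map a stable polynomial to a stable polynomial or to zero.
\item If $P$ and $f$ are stable, then $P(-\partial)f$ is stable or zero \cite{LS,BB}.
\item A stable multi-affine polynomial with real coefficients satisfies $\partial_xf\,\partial_yf\ge f\,\partial_x\partial_yf$ at all real points \cite{Bran}.
\end{enumerate}

\begin{theorem}\label{thm:LY}
The following polynomial is stable:
\[
\mathcal Z(h)=\sum_F\beta^{|F|}\prod_{T\in F}\Big(1+\sum_{x\in T}h_x\Big)=\sum_SZ(S)\prod_{x\in S}h_x .
\]
\end{theorem}

\begin{proof}
By \cite[Theorem~2.1]{BCHS}, $\mathcal Z(h)$ is the partition function of the $\mathbb H^{0|2}$ model. That is, it is the Grassmann integral of
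\[
\exp\Big(\sum_x(1+h_x)\xi_x\eta_x+\beta\sum_{xy}\big[(\xi_x-\xi_y)(\eta_x-\eta_y)-\xi_x\eta_x\xi_y\eta_y\big]\Big),
\]
where the second sum is over edges. Inserting $\xi_x\eta_x$ is the same as differentiating in $h_x$. With $L$ the graph Laplacian, this gives
\[
\mathcal Z(h)=\prod_{xy}(1-\beta\partial_{h_x}\partial_{h_y})\,\det\big(\beta L+I+\operatorname{diag}h\big).
\]
The determinant is stable because $L$ is real symmetric. The polynomial $1-\beta w_xw_y$ is stable because a product of two points of the upper half-plane is never positive. Now apply fact (2).
\end{proof}

\begin{lemma}\label{lem:pin}
For $x\notin S\cup S'$,
\[
\frac1{1+2d\beta}\le g_x(S)\le1,\qquad 0\le g_x(S)-g_x(S\cup S')\le1-g_x(S').
\]
\end{lemma}

\begin{proof}
The difference $Z(S)-Z(S\cup\{x\})$ is the weight of the forests that separate $S$ and join $x$ to $S$. Delete the first edge of the path from $x$ to $S$. The result separates $S\cup\{x\}$, and this map is at most $2d$-to-one. This proves the first pair of inequalities.

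Fact (3), applied at $h=0$ to $(\prod_{v\in S}\partial_{h_v})\mathcal Z$, gives $g_x(S\cup\{y\})\le g_x(S)$. Hence $g_x$ is decreasing. The ratio $\zeta(S\cup A)/\zeta(S)$ is a product of such factors, so it decreases in $S$ among sets $S$ disjoint from $A$.

Finally, consider the sum \eqref{e:path} for $S\cup S'$. Each path in it ends in $S$ or in $S'$. By the monotonicity just proved, its term is at most its term in the sum for $S$ or for $S'$, respectively. Therefore $1-g_x(S\cup S')\le(1-g_x(S))+(1-g_x(S'))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyper}]
Work first on a large torus. Let $B=\Lambda_{2R}$ and $\Sigma_j=\E\sum_T|T\cap B|^j$. Set $h_x=h$ on $B$ and $h_x=0$ elsewhere. By Theorem~\ref{thm:LY}, the resulting polynomial has only real zeros, so
\[
\E\prod_T(1+h|T\cap B|)=\prod_i(1+ha_i)\qquad\text{with }a_i\ge0.
\]
Thus the elementary symmetric functions $e_j$ of the sizes $|T\cap B|$ have expectations $e_j(a)$. The second and third power sums are $e_1^2-2e_2$ and $e_1^3-3e_1e_2+3e_3$, and $e_1=|B|$ is deterministic. Hence $\Sigma_j=\sum_ia_i^j$ for $j=2,3$, and so $\Sigma_3\le\Sigma_2^{3/2}$.

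For every $s>0$ we have $\Sigma_2\le|B|\,\E[|T_0|\wedge s]+\Sigma_3/s$. The choice $s=2\Sigma_2^{1/2}$ gives
\[
\Sigma_2\le2|B|\,\E\big[|T_0|\wedge2\Sigma_2^{1/2}\big].
\]
This inequality passes to the limit, with $\Sigma_2=\sum_{x,y\in B}\tau(x-y)$. The tail bound then gives $\Sigma_2\le C|B|\Sigma_2^{(1-1/\delta)/2}$, that is, $\Sigma_2\le C|B|^{2\delta/(\delta+1)}$. Since $\Sigma_2\ge|\Lambda_R|S_\tau(R)$, the claim follows.
\end{proof}

\section{A diffusive bound for critical paths}\label{sec:diff}

\subsection{Marked paths}

A \emph{marked path} is a pair $(\gamma,\omega)$, taken up to translation. Here $\omega$ is a finite connected subgraph of $\Z^d$, and $\gamma=(\gamma_0,\dots,\gamma_\ell)$ is a geodesic of $\omega$. We write $|\gamma|=\ell$ and $X=\gamma_\ell-\gamma_0$.

Let $W$ be a measure on marked paths. We assume that $W$ is invariant under $x\mapsto-x$, that $W$ has infinite total mass, and that $\sup_xW[X=x]<\infty$. For real $n\ge1$ let $z=e^{-1/n}$, and set
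\[
\chi_n=W[z^{|\gamma|}],\qquad D_n=W[(|\gamma|+1)z^{|\gamma|}],\qquad m_n=W[|X|^2z^{|\gamma|}].
\]
These are finite, because $W[|\gamma|=\ell]$ grows at most polynomially. We define two probability measures:
\begin{itemize}
\item $P_n$ gives a marked path the mass $z^{|\gamma|}W(\gamma,\omega)/\chi_n$;
\item $Q_n$ gives a triple $(\gamma,\omega,t)$ with $0\le t\le|\gamma|$ the mass $z^{|\gamma|}W(\gamma,\omega)/D_n$.
\end{itemize}

For $r\ge1$ and $r\le t\le|\gamma|-r$, the \emph{view} $V_r(t)$ consists of $(\gamma_{t-r},\dots,\gamma_{t+r})$ together with the union of all paths in $\omega$ of length at most $r$ from $\gamma_t$. Both are translated by $-\gamma_t$. For every other $t\in\Z$ we set $V_r(t)=\dagger$. For each $r$ there are finitely many views. A \emph{local function} of radius $r$ is a function $\varphi$ of $V_r$ with $|\varphi|\le1$. Given one, put
\[
A_T^\pm(t)=\frac1T\sum_{s=1}^T\varphi(V_r(t\pm s)).
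\]

For $0\le t<|\gamma|$ let $e_t$ be the edge $\gamma_t\gamma_{t+1}$. It is a \emph{bridge} if it lies on no cycle of $\omega$. Let $\cB$ be the event that $e_t$ exists and is a bridge. On $\cB$ we make two definitions.
\begin{itemize}
\item The \emph{past} is the marked path formed by $(\gamma_0,\dots,\gamma_t)$ and the component of $\gamma_t$ in $\omega\setminus e_t$.
\item The variable $\pi_m$ records $\gamma_{t+1}$ and the set of vertices of the past within graph distance $m$ of $\gamma_t$, translated by $-\gamma_t$.
\end{itemize}
The view $V_m(t)$ determines $\pi_m$ unless it equals $\dagger$.

The hypotheses are the following.

\smallskip\noindent\textbf{(H1) Submultiplicativity.}
Let $j\in\{2,3\}$, and let $h_i(x,\ell)\ge0$ be nonincreasing in $\ell$. Then
\[
W\Big[\sum_{0=t_0\le t_1\le\dots\le t_j=|\gamma|}\ \prod_{i=1}^jh_i(\gamma_{t_i}-\gamma_{t_{i-1}},t_i-t_{i-1})\Big]\le\prod_{i=1}^jW[h_i(X,|\gamma|)].
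\]

\noindent\textbf{(H2) Gluing.}
For every local function and every $\varepsilon>0$ there is $C$ such that, for all $n,T\ge1$ and $\delta\ge0$,
\[
(P_n\otimes P_n)\big[|A_T^-(|\gamma|)-A_T'^{+}(0)|\ge\delta\big]\le\varepsilon+C\frac{D_n}{\chi_n^2}\,Q_n\big[|A_T^-(t)-A_T^+(t)|\ge\delta-C/T\big].
\]
A prime refers to the second sample.

\smallskip\noindent\textbf{(H3) Bridges.}
Both of the following tend to $0$ when $n\to\infty$ (in the sense of $\limsup$) and then $K\to\infty$:
\begin{gather*}
Q_n[e_t\text{ lies on a cycle, but on none of length at most }K],\\
Q_n[\text{there is no bridge among }e_t,\dots,e_{t+K}].
\end{gather*}

\noindent\textbf{(H4) Approximate Markov property.}
\begin{itemize}
\item[(a)] There is $C$ such that $Q_n[\cB,\ \text{past}\in\cdot\,]\le CP_n$ for all $n$.
\item[(b)] There are $\varepsilon_m\to0$ with the following property. For all $m,n$ and every function $f$ of the past with $|f|\le1$, there is $\psi$ with $|\psi|\le1$ such that
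\[
\big|Q_n\big[\one_\cB\,(f-\psi(\pi_m))\,g(\gamma_{|\gamma|}-\gamma_t)\big]\big|\le\varepsilon_m\qquad\text{for all }g\colon\Z^d\to[-1,1].
\]
\end{itemize}

\begin{theorem}\label{thm:diff}
Under \textup{(H1)--(H4)}, we have $m_n\le n^{2+o(1)}$ and $W[|X|\le R]\ge R^{2-o(1)}$.
\end{theorem}

\subsection{Growth and decorrelation}

\begin{lemma}\label{lem:growth}
Under \textup{(H1)} and \textup{(H2)}, we have $c\chi_n^2\le D_n\le\chi_n^2$ and $cn\le\chi_n\le Cn$.
\end{lemma}

\begin{proof}
The upper bound on $D_n$ is (H1) with $j=2$. The lower bound is (H2) with $\delta=0$ and $\varepsilon=1/2$. As functions of $z\in[e^{-1},1)$ we have $(z\chi_n)'=D_n$. The derivative of $1/(z\chi_n)$ therefore lies in $[-e^2,-c]$. This function tends to $0$ as $z\uparrow1$, since $W$ has infinite mass. So it is comparable to $1-z$.
\end{proof}

\begin{proposition}\label{prop:decor}
Assume \textup{(H1)--(H4)}. Let $f_n(t)\in\R^d$ be a function of $(\gamma_s-\gamma_t)_{0\le s\le t}$ with $|f_n(t+1)-f_n(t)|\le2$. Let $g(t)=\gamma_{|\gamma|}-\gamma_t$. Suppose that $\sigma_n\to\infty$ and that
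\begin{equation}\label{e:UI}
Q_n[|f_n|^2+|g|^2]\le C\sigma_n^2,\qquad Q_n[|f_n|^2|g|^2]\le C\sigma_n^4 .
\end{equation}
Then $Q_n[f_n\cdot g]=o(\sigma_n^2)$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence on which the views $(V_r(t))_{r\ge1}$, $f_n/\sigma_n$ and $g/\sigma_n$ converge jointly in law. All limits in $n$ below are along this subsequence.

\emph{Step 1: a stationary limit.}
By Lemma~\ref{lem:growth}, $Q_n[V_r(t)=\dagger]\le2r\chi_n/D_n\to0$. The limiting views thus describe an object $\Xi$ consisting of a bi-infinite path through the origin and a graph containing it. Write $(\Xi,U,Y)$ for the joint limit and $\mu$ for its law. Let $\theta$ move the origin one step along the path.

Replacing $t$ by $t+1$ changes $Q_n$ by $o(1)$ in total variation, and it changes $f_n$ and $g$ by $O(1)$. Hence $(\theta\Xi,U,Y)$ has the same law as $(\Xi,U,Y)$.

We also write $\cB$ for the event that the first forward edge of the path in $\Xi$ lies on no cycle. By the first part of (H3), $\one_\cB$ can be approximated by functions of the views, uniformly for large $n$. The indicators of the bridges therefore converge jointly with the other variables. By the second part of (H3), the path in $\Xi$ contains a bridge almost surely. In particular $\mu[\cB]>0$.

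\emph{Step 2: $\Xi$ is ergodic.}
Fix a local function of radius $r$, and let $\delta>0$. By Birkhoff's theorem, the forward and backward averages $A_T^\pm$ in $\Xi$ converge almost surely to the same $\theta$-invariant limit $A$. Hence
\[
\lim_{T\to\infty}\limsup_{n\to\infty}Q_n\big[|A_T^-(t)-A_T^+(t)|\ge\delta/2\big]=0.
\]
Apply (H2), using $D_n\le\chi_n^2$, and then let $\varepsilon\to0$. This shows that $A_T^-(|\gamma|)-A_T'^+(0)\to0$ in probability under $P_n\otimes P_n$, as $n\to\infty$ and then $T\to\infty$. Comparing two independent samples with a third gives
\begin{equation}\label{e:conc}
\lim_{T\to\infty}\limsup_{n\to\infty}\,(P_n\otimes P_n)\big[|A_T^-(|\gamma|)-A_T'^-(|\gamma'|)|\ge\delta\big]=0.
\end{equation}
On $\cB$, the view at time $t-s$ is the same in the past as in the whole marked path whenever $s\ge r$. So $A_T^-(t)$ is within $2r/T$ of the same average computed in the past. By (H4a) and \eqref{e:conc},
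\[
(\mu\otimes\mu)\big[\cB\times\cB,\ |A-A'|>2\delta\big]=0 .
\]
As $\delta$ is arbitrary, $A$ is almost surely constant on $\cB$. Since $A$ is invariant and almost surely some shift of $\Xi$ lies in $\cB$, it is almost surely constant. This holds for every local function, so $\Xi$ is ergodic.

\emph{Step 3: $U$ and $Y$ are independent.}
For bounded $h$ and local $\varphi$, invariance and ergodicity give
\[
\mu[h(U,Y)\varphi(\Xi)]=\mu[h(U,Y)A_T^+]\longrightarrow\mu[h(U,Y)]\,\mu[\varphi(\Xi)] .
\]
Thus $(U,Y)$ is independent of $\Xi$.

Let $h_1,h_2$ be continuous with values in $[-1,1]$, and suppose $\mu[h_2(Y)]=0$. Apply (H4b) to $h_1(f_n/\sigma_n)$ and $h_2(\cdot/\sigma_n)$. Since $\pi_m$ takes finitely many values, the resulting functions $\psi$ converge along a further subsequence. In the limit,
\[
\big|\mu\big[\one_\cB\,(h_1(U)-\psi(\pi_m))\,h_2(Y)\big]\big|\le\varepsilon_m .
\]
Both $\one_\cB$ and $\pi_m$ are functions of $\Xi$, so the left side equals $\mu[\cB]\,|\mu[h_1(U)h_2(Y)]|$. Letting $m\to\infty$ shows that $U$ and $Y$ are independent.

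Finally, $Q_n[g]=0$ by the symmetry $x\mapsto-x$, and \eqref{e:UI} gives uniform integrability. Therefore $\sigma_n^{-2}Q_n[f_n\cdot g]\to\mu[U]\cdot\mu[Y]=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diff}}

Fix an integer $k\ge2$, and let $n=kL$ with $L\to\infty$ an integer. Extend $\gamma$ to all of $\Z$ by making it constant before time $0$ and after time $|\gamma|$. Put $\Delta_t^l=\gamma_t-\gamma_{t-l}$, so that $g(t-l)=g(t)+\Delta_t^l$. By telescoping,
\[
l|X|^2=\sum_{t\in\Z}\big(|g(t-l)|^2-|g(t)|^2\big)=\sum_{t\in\Z}\big(|\Delta_t^l|^2+2\Delta_t^l\cdot g(t)\big).
\]
The cross term vanishes unless $0\le t\le|\gamma|$. Divide by $l$, average over $L\le l<2L$, and integrate against $z^{|\gamma|}W$. With $f_n(t)=\sum_{l=L}^{2L-1}l^{-1}\Delta_t^l$, we obtain
\begin{equation}\label{e:split}
m_n\le\frac1{L^2}W\Big[z^{|\gamma|}\sum_{l=L}^{2L-1}\sum_{t\in\Z}|\Delta_t^l|^2\Big]+\frac{2D_n}LQ_n[f_n\cdot g].
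\end{equation}

Consider the first term. Each nonzero $\Delta_t^l$ equals $\gamma_{s'}-\gamma_s$, where $0\le s<s'\le|\gamma|$ are the times $t-l$ and $t$ truncated to $[0,|\gamma|]$. We have $s'-s\le2L$. A given pair $(s,s')$ arises
\begin{itemize}
\item at most once if neither time is an endpoint of $[0,|\gamma|]$;
\item at most $L$ times if exactly one is;
\item at most $2L^2$ times if both are.
\end{itemize}
Since $W[|X|^2\one_{|\gamma|\le2L}]\le e^2m_L$, (H1) and Lemma~\ref{lem:growth} bound the first term by
\begin{equation}\label{e:diag}
e^2m_L\Big(\frac{\chi_n^2}{L^2}+\frac{2\chi_n}L+2\Big)\le C_1k^2m_L ,
\end{equation}
where $C_1$ \emph{does not depend on $k$}.

For the second term, Jensen's inequality gives, for $0\le t\le|\gamma|$,
\[
|f_n(t)|^2\le\frac1L\sum_{s=0}^t|\gamma_t-\gamma_s|^2\one_{t-s\le2L}+|\gamma_t-\gamma_0|^2\one_{t\le2L}.
\]
Put $b=e^2m_L(\chi_n/L+1)$. By (H1),
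\[
D_nQ_n[|f_n|^2]\le b\chi_n,\qquad D_nQ_n[|g|^2]\le\chi_nm_n,\qquad D_nQ_n[|f_n|^2|g|^2]\le bm_n .
\]
Since $m_L\le m_n$, the bounds \eqref{e:UI} hold with $\sigma_n^2=n+m_n/n$ and a constant depending on $k$. Also $|f_n(t+1)-f_n(t)|\le2$. By Proposition~\ref{prop:decor}, the second term in \eqref{e:split} is $o(m_n+n^2)$ for fixed $k$.

Set $M(n)=m_n+n^2$. Combining this with \eqref{e:diag}, there is $C_2$ independent of $k$ such that
\[
M(kL)\le C_2k^2M(L)\qquad\text{for all }L\ge L_0(k).
\]
As $M$ is increasing, iteration gives $\limsup_n\log M(n)/\log n\le2+\log C_2/\log k$. Letting $k\to\infty$ proves $m_n\le n^{2+o(1)}$.

Finally, by Markov's inequality,
\[
W[|X|\le R]\ge\chi_n-m_n/R^2\ge cn-n^{2+o(1)}/R^2 .
\]
Take $n=R^{2-\varepsilon}$ with $\varepsilon>0$ arbitrary. \qed

\subsection{Two facts about diagrams}

\begin{lemma}\label{lem:diagram}
Let $J,u\colon\Z^d\to[0,\infty)$ be even functions, with $J$ positive semidefinite.
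\begin{enumerate}
\item[(i)] If $J(x)\to0$ as $|x|\to\infty$ and $(u*J*u)(0)<\infty$, then $(u*J*u)(v)\to0$ as $|v|\to\infty$.
\item[(ii)] $S_J(R)\le2^d(|\Lambda_{2R}|\nabla(J))^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\|a\|^2=\sum_{x,y}a(x)J(x-y)a(y)$. The Cauchy--Schwarz inequality for this form extends to nonnegative functions by monotone convergence. With $u_K=u\one_{\Lambda_K}$, it gives
\[
(u*J*u)(v)\le(u_K*J*u_K)(v)+2\|u\|\,\|u-u_K\|.
\]
Let $|v|\to\infty$ and then $K\to\infty$.

(ii) Let $\lambda$ be the largest eigenvalue of the matrix $(J(x-y))_{x,y\in\Lambda_{2R}}$. Testing against the constant vector gives $\lambda\ge2^{-d}S_J(R)$. The matrix is positive semidefinite, so $\lambda^3$ is at most the trace of its cube, which is at most $|\Lambda_{2R}|\nabla(J)$.
\end{proof}

The two-point functions of percolation and of the arboreal gas are positive semidefinite. Indeed, the matrix $(\one_{x\conn y})$ is positive semidefinite in every configuration, and the property is preserved by averages and limits. By (ii), for these models $\nabla(\tau)<\infty$ and \eqref{e:main} together imply $d\ge6$.

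\section{The arboreal gas and the self-avoiding walk}\label{sec:paths}

\subsection{Repulsive path weights}

Let $\zeta$ be a positive function on the finite subsets of $\Z^d$. Assume that it is invariant under translations and under $x\mapsto-x$, and that $\zeta(\emptyset)=\zeta(\{x\})=1$. Define $g_x(S)$ as in Section~\ref{sec:pin}, and assume that for distinct $x,y\notin S$,
\begin{equation}\label{e:rep}
\kappa\le g_x(S)\le1,\qquad0\le g_x(S)-g_x(S\cup\{y\})\le\kappa J(x-y).
\end{equation}
Here $\kappa>0$, and $J\ge0$ is even and positive semidefinite, with $J(0)\ge1$ and $J(x)\to0$ as $|x|\to\infty$.

Give each path the weight $w(\gamma)=\beta^{|\gamma|}\zeta(\gamma)$, and give weight zero to walks that are not self-avoiding. Let $u(x)$ be the total weight of the paths from $0$ to $x$. Let $u^{>K}(x)$ be the contribution of those of length greater than $K$.

Write $I(A,B)=\sum_{x\in A,\,y\in B}J(x-y)$. Adding the points of $B$ one at a time and using \eqref{e:rep}, we find for pairwise disjoint $S,A,B$ that
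\begin{equation}\label{e:inter}
(1-I(A,B))\frac{\zeta(S\cup B)}{\zeta(S)}\le\frac{\zeta(S\cup A\cup B)}{\zeta(S\cup A)}\le\frac{\zeta(S\cup B)}{\zeta(S)} .
\end{equation}
Taking $S$ to be the common endpoint of two paths, the upper bound gives
\begin{equation}\label{e:sub}
w(\gamma^1\gamma^2)\le w(\gamma^1)w(\gamma^2)
\end{equation}
for their concatenation.

\begin{proposition}\label{prop:paths}
If $\sum_xu(x)=\infty$ and $(u*J*u)(0)<\infty$, then $S_u(R)\ge R^{2-o(1)}$.
\end{proposition}

\begin{proof}
Let $W$ give the mass $w(\gamma)$ to the marked path with $\omega=\gamma$. Since $J(0)\ge1$, the function $u$ is square summable, hence bounded. We verify the hypotheses of Theorem~\ref{thm:diff}. Hypothesis (H1) follows from \eqref{e:sub}.

\emph{(H2).} Take two independent samples from $P_n$. Translate them so that $\gamma^1$ ends at $0$ and $\gamma^2$ starts at a vertex $v$. By \eqref{e:sub}, $\gamma^1$ visits $x$ with probability at most $u(x)$, and $\gamma^2$ does so with probability at most $u(x-v)$. Thus the expectation of $I(\gamma^1,\gamma^2)$ is at most $(u*J*u)(v)$. By Lemma~\ref{lem:diagram}, we can fix $v$ so that $I(\gamma^1,\gamma^2)\le1/2$ with probability at least $1-\varepsilon/2$. On this event the paths are disjoint, as $J(0)\ge1$.

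Fix a box $\Lambda$ containing $0$ and $v$. The path $\gamma^2$ visits $\Lambda$ after its first $K$ steps with probability at most $\sum_{x\in\Lambda}u^{>K}(x-v)$. A similar bound holds for visits of $\gamma^1$ before its last $K$ steps. Fix $K$ so that these two events have total probability at most $\varepsilon/2$. The choices of $v,\Lambda,K$ do not depend on $n$.

Outside these exceptional events, we perform the following \emph{surgery}. Let $\alpha^1$ be the part of $\gamma^1$ up to its first vertex $a_1$ in $\Lambda$. Let $\alpha^2$ be the part of $\gamma^2$ from its last vertex $a_2$ in $\Lambda$. Let $\rho$ be a path in $\Lambda$ from $a_1$ to $a_2$, chosen by a fixed rule. Set
\[
\gamma=\alpha^1\rho\,\alpha^2,\qquad t=|\alpha^1| .
\]
This is a self-avoiding path, and $|\gamma|\le|\gamma^1|+|\gamma^2|+|\Lambda|$. Each pair $(\gamma,t)$, up to translation, arises from a bounded number of pairs $(\gamma^1,\gamma^2)$, because at most $K$ steps were removed from each.

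By \eqref{e:rep}, and by \eqref{e:inter} with $S=\emptyset$,
\[
\zeta(\gamma)\ge\tfrac12\kappa^{|\Lambda|}\zeta(\alpha^1)\zeta(\alpha^2)\ge\tfrac12\kappa^{|\Lambda|}\zeta(\gamma^1)\zeta(\gamma^2).
\]
Hence $z^{|\gamma^1|+|\gamma^2|}w(\gamma^1)w(\gamma^2)\le Cz^{|\gamma|}w(\gamma)$.

The surgery shifts times by a bounded amount. It changes only the views at vertices within distance $r+1$ of $\Lambda$, and a self-avoiding path has boundedly many of these. So the averages $A_T^-(t)$ and $A_T^+(t)$ for $\gamma$ are within $C/T$ of $A_T^-(|\gamma^1|)$ for $\gamma^1$ and of $A_T^+(0)$ for $\gamma^2$, respectively. Summing over $(\gamma^1,\gamma^2)$ proves (H2). In particular, Lemma~\ref{lem:growth} now applies.

\emph{(H3).} There are no cycles, and $Q_n[t+K\ge|\gamma|]\le(K+1)\chi_n/D_n\to0$.

\emph{(H4).} Place $\gamma_t$ at the origin. For a path $\alpha$ ending at $0$, define
\[
R(\alpha;g)=\sum_{\alpha'}\frac{w(\alpha\alpha')}{w(\alpha)}z^{|\alpha'|}g(\alpha'_{|\alpha'|}),
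\]
the sum being over paths from $0$ of positive length. Then
\[
Q_n[\one_\cB fg]=\frac1{D_n}\sum_\alpha w(\alpha)z^{|\alpha|}f(\alpha)R(\alpha;g).
\]
By \eqref{e:sub}, $R(\alpha;1)\le\chi_n$. Together with $\chi_n^2\le CD_n$, this proves (a).

For (b), let $\alpha_{(m)}$ consist of the last $m$ steps of $\alpha$, or all of $\alpha$ if it is shorter. We claim that
\[
0\le\frac{w(\alpha_{(m)}\alpha')}{w(\alpha_{(m)})}-\frac{w(\alpha\alpha')}{w(\alpha)}\le w(\alpha')\,I(\alpha\setminus\alpha_{(m)},\alpha').
\]
If $\alpha\alpha'$ is self-avoiding, this follows from \eqref{e:inter} and \eqref{e:sub}. Otherwise the second fraction vanishes, and either the first vanishes too or $I(\alpha\setminus\alpha_{(m)},\alpha')\ge1$.

Sum this bound, using \eqref{e:sub} once more. For $|g|\le1$ we get
\begin{equation}\label{e:trunc}
\frac1{D_n}\sum_\alpha w(\alpha)z^{|\alpha|}\,\big|R(\alpha_{(m)};g)-R(\alpha;g)\big|\le\frac{\chi_n^2}{D_n}(u^{>m}*J*u)(0).
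\end{equation}
The right side tends to $0$ as $m\to\infty$, uniformly in $n$, by dominated convergence.

The quantity $R(\alpha_{(m)};g)$ depends on $\alpha$ only through the vertex set of $\alpha_{(m)}$, which is part of $\pi_m$. Let $\psi$ be the conditional mean of $f$ given this set, under the weights $w(\alpha)z^{|\alpha|}$. Then
\[
\sum_\alpha w(\alpha)z^{|\alpha|}(f-\psi)R(\alpha_{(m)};g)=0 ,
\]
and (b) follows from \eqref{e:trunc}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:forest} and~\ref{thm:saw}}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Pass to a further subsequence of tori along which $\zeta(S)$ converges for every finite $S\subset\Z^d$. By Lemma~\ref{lem:pin}, the limit satisfies \eqref{e:rep} with $\kappa=(1+2d\beta)^{-1}$ and $J=\tau/\kappa$. Here $J(x)\to0$ because $\sum_x\tau(x)^2\le\nabla(\tau)$.

By \eqref{e:path}, $w(\gamma)=\lim_N\PP_{N,\beta}[\gamma\subset F]$. Fatou's lemma gives $u\le\tau$, so $(u*J*u)(0)\le\nabla(\tau)/\kappa<\infty$.

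It remains to check that $u$ is not summable. Let $c_\ell$ be the total weight of the paths of length $\ell$ from $0$. If $0\conn x$, then either the connecting path has length less than $\ell$, or the forest contains a path of length $\ell$ from $0$. Hence $\tau(x)\le u(x)+c_\ell$ for every $\ell$. If $u$ were summable, then $c_\ell\to0$, and $\tau=u$ would be summable too.

Proposition~\ref{prop:paths} now gives \eqref{e:main}, and Lemma~\ref{lem:diagram}(ii) gives $d\ge6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saw}]
Take $\zeta\equiv1$, $\beta=1/\mu_d$, $\kappa=1$ and $J=\one_{\{0\}}$. Then $u=\tau$. This function is not summable, since there are at least $\mu_d^\ell$ self-avoiding paths of length $\ell$. Proposition~\ref{prop:paths} gives \eqref{e:main}. By Cauchy--Schwarz, $S_\tau(R)^2\le|\Lambda_R|\sum_x\tau(x)^2$, so $d\ge4$.
\end{proof}

\section{Bernoulli percolation}\label{sec:perc}

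Let $p=p_c\in(0,1)$, and assume that $\nabla(\tau)<\infty$. We use the following classical facts; see \cite{Gri}.

First, $\sum_x\tau(x)=\infty$ \cite{AN}. Second, uniqueness of the infinite cluster and the Harris inequality give $\tau(x)\ge\PP[0\conn\infty]^2$. Since $\tau$ is square summable, all clusters are therefore finite. Let $\tau^{>K}(x)$ be the probability that some open path of length greater than $K$ joins $0$ to $x$. Then $\tau^{>K}\le\tau$ and $\tau^{>K}(x)\to0$ for each $x$, so
\[
\nabla_K:=(\tau^{>K}*\tau*\tau)(0)\longrightarrow0\qquad\text{as }K\to\infty.
\]

Third, we use the BK inequality \cite{BK} in a weighted form. Write $\operatorname{dist}$ for the graph distance along open edges. Let $h_i\ge0$ be nonincreasing, with $h_i(\infty)=0$. Then
\begin{equation}\label{e:BK}
\E\Big[\max\prod_ih_i(|\rho_i|)\Big]\le\prod_i\E\big[h_i(\operatorname{dist}(a_i,b_i))\big],
\end{equation}
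where the maximum is over edge-disjoint open paths $\rho_i$ from $a_i$ to $b_i$, and is zero if there are none. This follows from the usual inequality by writing each $h_i$ as a positive mixture of indicators $\one_{|\rho_i|\le s}$. In the same way, we may require a path to be longer than $K$, and its factor is then $\tau^{>K}(b_i-a_i)$.

Define
\[
W(\gamma,\omega)=\frac{\PP[\text{the open cluster of }\gamma_0\text{ is }\omega]}{\#\{\text{geodesics of }\omega\text{ with the same endpoints as }\gamma\}} .
\]
In words, we sum over the endpoint and choose a geodesic uniformly. Then $W[X=x]=\tau(x)$ and $\chi_n=\sum_x\E[z^{\operatorname{dist}(0,x)}]$. By Theorem~\ref{thm:diff} and Lemma~\ref{lem:diagram}(ii), Theorem~\ref{thm:perc} follows once we verify (H1)--(H4). Hypothesis (H1) is immediate from \eqref{e:BK}, since the pieces of a path are edge-disjoint.

\subsection{Gluing}

Fix a local function of radius $r$. Realise two independent samples from $P_n$ as geodesics $\gamma^1,\gamma^2$ in full configurations $\xi^1,\xi^2$. Translate them so that $\gamma^1$ ends at $0$ and $\gamma^2$ starts at $v$. Let $\mathcal C$ be the cluster of $0$ in $\xi^1$.

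A vertex of $\mathcal C$ is joined to $\gamma^1$ by an open path edge-disjoint from $\gamma^1$. So by \eqref{e:BK}, $x\in\mathcal C$ with probability at most $(\tau*\tau)(x)$. Similarly, $x\in\gamma^2$ with probability at most $\tau(x-v)$. By Lemma~\ref{lem:diagram}(i), we can fix $v$ such that, with probability at least $1-\varepsilon/2$, the $\ell^\infty$ distance between $\mathcal C$ and $\gamma^2$ exceeds $r+1$.

Choose $\Lambda$ and $K$ as in the proof of Proposition~\ref{prop:paths}, using $\tau^{>K}$ in place of $u^{>K}$. Outside an event of probability at most $\varepsilon$, the surgery from that proof produces a path $\gamma=\alpha^1\rho\,\alpha^2$ and a time $t$. We now construct a configuration to go with it.

Let $\hat\xi$ agree with $\xi^1$ on the edges with an endpoint in $\mathcal C$, and with $\xi^2$ elsewhere. Both $\gamma^1$ and $\gamma^2$ are open in $\hat\xi$, and they lie in different clusters. Obtain $\xi$ from $\hat\xi$ by resetting the edges with an endpoint in $\Lambda$: open those that belong to $\gamma$, and close all the others.

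In $\xi$ with the edges of $\rho$ removed, the components of $a_1$ and $a_2$ are distinct. They are open subgraphs of $\xi^1$ and of $\xi^2$, respectively, and the interior vertices of $\rho$ are isolated. It follows that $\gamma$ is a geodesic of $\xi$.

Any geodesic of $\xi$ with the endpoints of $\gamma$ consists of a geodesic in the first component, then $\rho$, then a geodesic in the second. Attaching the discarded pieces of $\gamma^1$ and $\gamma^2$ to these two parts gives geodesics of $\xi^1$ and $\xi^2$. Let $n_1,n_2,n_\xi$ denote the numbers of geodesics with the endpoints of $\gamma^1,\gamma^2,\gamma$ in $\xi^1,\xi^2,\xi$, respectively. We have shown that
\begin{equation}\label{e:geo}
n_\xi\le n_1n_2 .
\end{equation}

At a vertex of $\alpha^1$ or $\alpha^2$ at distance more than $r+1$ from $\Lambda$, the view is unchanged. For $\alpha^1$ this holds because the view lies in $\mathcal C$. For $\alpha^2$ it holds because $\gamma^2$ is far from $\mathcal C$. As before, each of the two averages in (H2) changes by at most $C/T$.

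It remains to compare weights. Fix $\gamma^1$ and $\gamma^2$, and hence $\gamma$. Their mass under $P_n\otimes P_n$ is obtained by integrating
\[
\chi_n^{-2}\,\frac{z^{|\gamma^1|+|\gamma^2|}}{n_1n_2}\,\one\{\gamma^i\text{ is a geodesic of }\xi^i\text{ for }i=1,2\}
\]
against $\PP\otimes\PP$. Restrict the integral to the event on the left of (H2), with the exceptional event removed. By \eqref{e:geo}, the integrand is then at most
\[
C\chi_n^{-2}\,\frac{z^{|\gamma|}}{n_\xi}\,\one\big\{\gamma\text{ is a geodesic of }\xi,\ |A_T^-(t)-A_T^+(t)|\ge\delta-C/T\big\},
\]
which depends only on $\xi$.

Under $\PP\otimes\PP$ the configuration $\hat\xi$ has law $\PP$, since $\mathcal C$ is determined by the edges that touch it. So $\xi$ has the law $\PP$ conditioned on the states of a fixed finite set of edges, and this law is at most $C\PP$. Each $(\gamma,t)$ arises from boundedly many pairs $(\gamma^1,\gamma^2)$. Summing over these pairs proves (H2). By Lemma~\ref{lem:growth}, $\chi_n^2\le CD_n$ and $\chi_n/D_n\to0$.

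\subsection{Bridges}

Suppose that $e_t$ lies on a cycle, but on none of length at most $K$. Then an open path, edge-disjoint from $\gamma$ and with no interior vertex on it, joins some $a\in\{\gamma_0,\dots,\gamma_t\}$ to some $b\in\{\gamma_{t+1},\dots,\gamma_{|\gamma|}\}$. Together with the part of $\gamma$ between $a$ and $b$, it forms a cycle through $e_t$. This cycle has length greater than $K$, so one of its three arcs between $a$, $\gamma_t$ and $b$ is longer than $K/3$. Apply \eqref{e:BK} to these arcs and to the two remaining pieces of $\gamma$. The event has $Q_n$-probability at most $3\nabla_{K/3}\chi_n^2/D_n$.

Suppose next that $t+K<|\gamma|$ and that none of $e_t,\dots,e_{t+K}$ is a bridge. Let $\gamma_s,\dots,\gamma_{s'}$ be the maximal bridge-free part of $\gamma$ containing these edges. It lies in a single $2$-edge-connected component of $\omega$, and the rest of $\gamma$ uses no edge of this component. By Menger's theorem, the component contains two edge-disjoint paths from $\gamma_s$ to $\gamma_{s'}$. Both have length at least $s'-s>K$, since $\gamma$ is a geodesic.

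The number of times $t$ that lead to a given pair $(s,s')$ is at most $s'-s$, which is at most the number of vertices on the first of these two paths. Summing over such a vertex and applying \eqref{e:BK} bounds the probability by $\nabla_K\chi_n^2/D_n$. Finally, $Q_n[t+K\ge|\gamma|]\le(K+1)\chi_n/D_n$. This proves (H3).

\subsection{The Markov property}

Place $\gamma_t$ at the origin, and write $e=\{0,v\}$ for the edge $e_t$. Let $\mathcal C_e$ be the cluster of $0$ when $e$ is declared closed. For a vertex set $A$, let $\operatorname{dist}_A$ be the distance along open paths that avoid $A$, and put
\[
R_v(A;g)=\sum_yg(y)\,\E[z^{\operatorname{dist}_A(v,y)}].
\]
Let $L$ be the finite measure on triples $(v,\mathcal C_e,\alpha)$ obtained as follows. Sum over the neighbours $v$ of $0$ and over $x\in\Z^d$. Sample $\mathcal C_e$, restricted to the event that $x\in\mathcal C_e$ and $v\notin\mathcal C_e$. Choose a uniform geodesic $\alpha$ of $\mathcal C_e$ from $x$ to $0$, and weight the outcome by $z^{|\alpha|}$.

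Given $\mathcal C_e$, the edge $e$ and the edges with no endpoint in $\mathcal C_e$ are independent Bernoulli variables. Moreover, a uniform geodesic through a bridge restricts to a uniform geodesic on either side of it. Hence
\begin{equation}\label{e:markov}
Q_n[\one_\cB fg]=\frac{pz}{D_n}\,L\big[f\,R_v(\mathcal C_e;g)\big].
\end{equation}
We have $R_v(A;1)\le\chi_n$. Also, the law of $\mathcal C_e$ is at most $(1-p)^{-1}$ times the law of the cluster of $0$. So the law of the past on $\cB$ is at most $2d\,p(1-p)^{-1}\chi_n^2D_n^{-1}P_n$. This is (H4a).

Let $\mathcal C_e^m$ be the set of vertices within graph distance $m$ of $0$ in $\mathcal C_e$. The distances from $v$ to $y$ avoiding $\mathcal C_e^m$ and avoiding $\mathcal C_e$ are equal unless a shortest path avoiding the first set visits $\mathcal C_e\setminus\mathcal C_e^m$. By \eqref{e:BK}, for $|g|\le1$,
\[
\big|R_v(\mathcal C_e^m;g)-R_v(\mathcal C_e;g)\big|\le\chi_n\sum_{a\in\mathcal C_e\setminus\mathcal C_e^m}\tau(a-v).
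\]
Any vertex $a$ in this sum is joined to a vertex $b$ of $\alpha$ by a path edge-disjoint from $\alpha$. Either this path or the part of $\alpha$ from $b$ to $0$ is longer than $m/2$. Hence, for each $v$, the $L$-measure of the event $a\in\mathcal C_e\setminus\mathcal C_e^m$ is at most $2\chi_n(\tau^{>m/2}*\tau)(a)$. The Harris inequality gives $p\,\tau(a-v)\le\tau(a)$. Therefore
\[
\frac{pz}{D_n}\,L\big[|R_v(\mathcal C_e^m;g)-R_v(\mathcal C_e;g)|\big]\le4d\,\nabla_{m/2}\frac{\chi_n^2}{D_n}\le C\nabla_{m/2}.
\]
Now $\pi_m=(v,\mathcal C_e^m)$. Let $\psi(\pi_m)$ be the conditional mean of $f$ given $\pi_m$ under $L$. Then $L[(f-\psi)R_v(\mathcal C_e^m;g)]=0$. By \eqref{e:markov}, (H4b) holds with $\varepsilon_m=2C\nabla_{m/2}$. This completes the proof of Theorem~\ref{thm:perc}. \qed

\appendix
\section{The critical point of the arboreal gas}\label{app}

\begin{proposition}
For $d\ge3$, no limiting two-point function at $\beta_c$ is summable.
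\end{proposition}

\begin{proof}
Suppose that one is. Define $w$ and $c_\ell$ as in the proof of Theorem~\ref{thm:forest}. Then $\sum_\ell c_\ell<\infty$, and we fix $\ell\ge1$ with $c_\ell\le1/4$. Let $c_\ell^N(\beta)$ be the expected number of paths of length $\ell$ from $0$ that are contained in the forest under $\PP_{N,\beta}$.

Let $B\supset\Lambda_\ell$ be a box, and let $B^c$ be its complement in a large torus. For $S\subset B$ and $x\in B\setminus S$, the ratio $g_x(S\cup B^c)$ involves only the edges that touch $B$. It is thus independent of $N$ and continuous in $\beta$. Put
\[
\eta(B,\beta)=\max_{x\in\Lambda_\ell}\big(1-g_x(B^c)\big).
\]
In the sum \eqref{e:path} for $1-g_x(B^c)$, remove the last step of each path and use the monotonicity in Lemma~\ref{lem:pin}. Letting $N\to\infty$ along the subsequence gives
\[
\eta(B,\beta_c)\le2d\beta_c\sum_{j\ge r_B-1}c_j,
\]
where $r_B$ is the distance from $\Lambda_\ell$ to $B^c$. So $\eta(B,\beta_c)\to0$ as $B\uparrow\Z^d$.

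By Lemma~\ref{lem:pin}, $0\le g_x(S)-g_x(S\cup B^c)\le\eta(B,\beta)$ for $x\in\Lambda_\ell$. Now write each $\zeta(\gamma)$ as a product of $\ell+1$ factors $g_x$. This shows that, for all large $N$, the number $c_\ell^N(\beta)$ is within $(\ell+1)(2d\beta)^\ell\eta(B,\beta)$ of a continuous function of $\beta$ that does not depend on $N$.

Taking $B$ large, we conclude that $c_\ell^N(\beta)\le1/2$ for all large $N$ and all $\beta$ in a neighbourhood of $\beta_c$. The inequality \eqref{e:sub} holds on the torus as well, so
\[
\E_{N,\beta}|T_0|=\sum_{j\ge0}c_j^N(\beta)\le2\sum_{j<\ell}(2d\beta)^j
\]
for these $N$ and $\beta$. This contradicts the definition of $\beta_c$.
\end{proof}

\end{document}
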